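# Malle's conjecture for nilpotent groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an asymptotic formula for the number of extensions of a number field with any given nilpotent Galois group, in any transitive permutation representation. More generally, we count the proper solutions of any embedding problem with nilpotent kernel, ordered by any height. This proves Malle's conjecture and Alberts' twisted version of it for nilpotent groups, with the necessary cyclotomic correction to the power of the logarithm. The results are unconditional.

## 1. Introduction

Let $k$ be a number field and $\Gamma=\mathrm{Gal}(\bar k/k)$. For a transitive group $G\subset S_n$, let $N(k,G;X)$ count the degree $n$ extensions of $k$ with Galois group $G$ and discriminant of norm at most $X$. Malle [Ma] conjectured that
$$N(k,G;X)\sim cX^{1/a(G)}(\log X)^{b(k,G)-1}.$$
Here $a(G)$ is the least index of a nontrivial element, and $b(k,G)$ is the number of cyclotomic orbits of conjugacy classes of that index.

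Klüners [K1] showed that cyclotomic subfields can raise the power of the logarithm. Türkelli and then Wang [Wa] proposed corrected powers. Alberts [Al] formulated a twisted conjecture, in which the subfield fixed by a normal subgroup $T$ is prescribed. Loughran and Santens [LS1, LS2] conjectured the leading constant.

For nilpotent groups the best previous results are the following.

* Wright [Wr] treated abelian groups. For abelian $T$, Alberts [Al] found the order of growth in the twisted problem, and Alberts and O'Dorney [AO] found the asymptotic.
* Klüners and Malle [KM] found the power of $X$ in the regular representation. Koymans and Pagano [KP] gave upper bounds that are sharp up to logarithms, and an asymptotic when the elements of minimal index are central.
* Alberts, Lemke Oliver, Wang and Wood [ALWW] proved an asymptotic whenever the elements of minimal index commute.
* Further special groups and families were treated by Klüners [K2], Fouvry and Koymans [FK], Shankar and Varma [SV], and Alberts and Bucur [AB].

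The general case has been open even in nilpotency class two; see [AB].

### 1.1. Results

**Theorem 1.1.** *Let $k$ be any number field and $G\subset S_n$ any nontrivial transitive nilpotent group, of exponent $e$. There are $c>0$ and an integer $b^*\ge b(k,G)$ such that*
$$N(k,G;X)\sim cX^{1/a(G)}(\log X)^{b^*-1}.$$
*The fields whose Galois closure is linearly disjoint from $k(\mu_e)$ satisfy such a formula with Malle's original $b(k,G)$ in place of $b^*$.*

**Theorem 1.2.** *Let $G\subset S_n$ be any transitive group and $T\ne1$ a nilpotent normal subgroup of exponent $e$. Let $\pi:\Gamma\to G$ be a homomorphism with $\pi(\Gamma)T=G$, and let $F$ be the field cut out by $\pi \bmod T$. The number of surjections $\varphi:\Gamma\to G$ with $\varphi\equiv\pi \bmod T$ and discriminant of norm at most $X$ is asymptotic to*
$$cX^{1/a(T)}(\log X)^{b^*-1},\qquad c>0.$$
*Those whose field is linearly disjoint from $F(\mu_e)$ over $F$ satisfy such a formula with Alberts' $b(k,T(\pi))$ in place of $b^*$.*

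Theorem 1.1 is the case $T=G$. The integer $b^*$ is described below. Both theorems follow from a result on embedding problems.

Let $K/k$ be a finite Galois extension and let
$$1\to G\to\mathcal G\to \mathrm{Gal}(K/k)\to1$$
be an exact sequence of finite groups. Assume that $G\neq1$ is nilpotent and that $K$ contains the roots of unity of order $\exp G$. A *solution* is a continuous homomorphism $\varphi:\Gamma\to\mathcal G$ lifting $\Gamma\to\mathrm{Gal}(K/k)$. It is *proper* if it is surjective. Local solutions, on decomposition groups $\Gamma_v$, are defined in the same way.

The group $\mathcal G$ acts on $G(-1)=\mathrm{Hom}(\hat{\mathbb Z}(1),G)$ by $(e\xi)(\tau)=e\,\xi(e^{-1}\tau)\,e^{-1}$. A *type* is a nontrivial orbit. At a prime $q\nmid|G|$ unramified in $K$, a ramified local solution has a type, given by its restriction to inertia.

Let $f$ be a function from types to $\mathbb Z_{>0}\cup\{\infty\}$, not identically $\infty$. A *height* is a product $H(\varphi)=\prod_vH_v(\varphi_v)$ of $G$-conjugation invariant functions with values in $(0,\infty]$. For $q$ outside a finite set $S_0$ we require $H_q=1$ on unramified local solutions and $H_q=\mathbf Nq^{f(\Omega)}$ on those of type $\Omega$. The value $\infty$ lets us impose local conditions and forbid types. We take $S_0$ to contain the places dividing $2|G|\infty$ and those ramified in $K$.

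Put $a=\min f$. The types with $f=a$ are *minimal*, and $b$ is their number.

**Theorem 1.3.**

(i) *If there is a proper solution of finite height, then the number of proper solutions with $H(\varphi)\le X$ is asymptotic to $cX^{1/a}(\log X)^{b-1}$ with $c>0$.*

(ii) *Suppose that the minimal types generate $G$. Then the same holds as soon as there is one solution $\varphi_0$ of finite height, proper or not. If $S_0$ contains the places where $\varphi_0$ ramifies, then*
$$c=\frac{|G|}{|\mathrm{Hom}(G,\mu)^\Gamma|\,a^{b-1}(b-1)!}\sum_{\rho\in B}\ \lim_{s\to1/a^+}(as-1)^b\prod_v\frac1{|G|}\sum_{\varphi_v}\frac{\exp(2\pi i\,\mathrm{inv}_v\,\varphi_v^*\rho)}{H_v(\varphi_v)^s}.$$

Here $\mu$ is the group of roots of unity of order dividing a power of $2|G|$, and $\Gamma_{S}$ is the Galois group of the maximal extension $k_S/k$ unramified outside $S$. The finite group $B$ is the cokernel of
$$H^2(\Gamma_{S_0},\mu)\to H^2(\mathcal G\times_{\mathrm{Gal}(K/k)}\Gamma_{S_0},\mu).$$
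Thus $c$ is a multiple of the volume of a Brauer–Manin set, in the form conjectured in [LS1]. In case (i), $c$ is a convergent sum of such constants.

*Proof of Theorems 1.1 and 1.2.* Put $K=F(\mu_e)$ and $\mathcal G_0=G\times_{G/T}\mathrm{Gal}(K/k)$. The surjections to be counted are the proper solutions for the subgroups $\mathcal G\subset\mathcal G_0$ that map onto both factors. The discriminant is a height, with $f$ the index.

Subgroups with $\mathcal G\cap T=1$ contribute $O(1)$. For the others, part (ii) with $f\equiv1$ shows that a proper solution exists whenever a solution does. In particular $\mathcal G_0$ has one, and it has $b(k,T(\pi))$ minimal types. Now apply (i) to each $\mathcal G$. ∎

So $b^*$ is the largest number of minimal types among the solvable problems $\mathcal G$ with $a(\mathcal G\cap T)=a(T)$. For $T=G$ this is Wang's corrected exponent.

Theorem 1.3 also covers the ordering by the product of ramified primes, finitely many local conditions, and restricted ramification types.

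### 1.2. Method

We fix all but boundedly many of the ramified primes and average over the rest. Poisson summation, as in [AO], removes a central subgroup of $G$. The price is a phase attached to a class in degree three, an arithmetic Chern–Simons invariant in the sense of Kim [Ki]. We therefore prove an equidistribution theorem that allows every such phase.

The phase is polynomial in the primes, and Cauchy–Schwarz lowers its degree without increasing the last term of the lower central series. These two operations give an induction. At its base lie the abelian cocycles of Eilenberg and Mac Lane [EM].

Taking differences over grids of primes is an idea from Smith's work [Sm], which Demeio [De] also used for the Grunwald problem. The doubling step is modelled on the Gowers and Host–Kra norms. The main analytic input is the Chebotarev theorem of Lemke Oliver and Smith [LOS].

## 2. Cohomological tools

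### 2.1. Conventions

In §§2–4, fix an even integer $\ell$ and a finite Galois extension $K/k$ containing $\mu_p$ for every prime $p\mid\ell$. An *$\ell$-group* is a finite group of order dividing a power of $\ell$. Put $\mu=\bigcup_j\mu_{\ell^j}$, written additively, and $N^*=\mathrm{Hom}(N,\mu)$.

The sets of places $S,T$ are finite and contain the places dividing $\ell\infty$ and those ramified in $K$. Cochains are continuous and normalized, and inflation maps are omitted from the notation.

Write $\mathbf e(t)=\exp(2\pi it)$, and $\mathbf e_v(c)=\mathbf e(\mathrm{inv}_vc)$ for $c\in Z^2(\Gamma_v,\mu)$. We use local and Poitou–Tate duality [Mi, Ch. I]. In particular,
$$H^3(\Gamma_v,\mu)=H^3(\Gamma_S,\mu)=0,\qquad \prod_{v\in S}\mathbf e_v(c)=1\quad\text{for } c\in Z^2(\Gamma_S,\mu).$$

Let $A$ be a $\Gamma_T$-module that is an $\ell$-group. For $v\in T$, let $F_v$ be a function on $H^1(\Gamma_v,A)$, and put
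$$\hat F_v(\beta)=|A|^{-1}\sum_{\chi\in Z^1(\Gamma_v,A)}F_v(\chi)\,\mathbf e_v(\beta\cup\chi).$$
The Poisson formula states that
$$\sum_{\chi\in Z^1(\Gamma_T,A)}\prod_{v\in T}F_v(\chi)=\sum_{\beta\in Z^1(\Gamma_T,A^*)}\prod_{v\in T}\hat F_v(\beta).\tag{2.1}$$
Indeed, the images of the two global groups in local cohomology are exact annihilators, so (2.1) holds up to a constant independent of the $F_v$. When each $F_v$ is the indicator function of $0$, it is Wiles' formula for Selmer groups. Compare [AO].

### 2.2. Gerbes

A *gerbe over $S$* is an extension of profinite groups
$$1\to G\to E\to\Gamma_S\to1$$
in which $G$ is a nontrivial nilpotent $\ell$-group. We require $G$ to have an $E$-stable series on whose factors the preimage of $\mathrm{Gal}(k_S/K)$ acts trivially. All constructions below preserve this condition.

For $T\supset S$ put $E_T=E\times_{\Gamma_S}\Gamma_T$. A *$T$-point* is a homomorphic section of $E_T\to\Gamma_T$. The gerbe is *split* if it has an $S$-point. A *local point* at $v$ is a homomorphism $\Gamma_v\to E$ over $\Gamma_S$. Let $B(E)$ be the cokernel of $H^2(\Gamma_S,\mu)\to H^2(E,\mu)$.

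Kummer theory in the fixed field $K$, applied along the series, gives the *trivial bounds*
$$\#\{T\text{-points}\}\le C^{|T|},\qquad\#\{\text{local points at }v\}\le C,\qquad |B(E)|\le C^{|S|}.$$
Here $C$ depends only on $k$, $K$ and $|G|$. The last bound uses $|B(E)|\le|H^2(G,\mu)|\,|H^1(\Gamma_S,G^*)|$.

### 2.3. Residues

Let $\mathcal I=\varprojlim\mu_{\ell^j}$, so that $G(-1)=\mathrm{Hom}(\mathcal I,G)$ and $\mathrm{Hom}(\mathcal I,\mu)\subset\mathbb Q/\mathbb Z$. For $q\notin S$, choose a Frobenius lift $\sigma_q\in\Gamma_q$. Local points at $q$ factor through the quotient
$$\Pi_q=\mathcal I\rtimes\overline{\langle\sigma_q\rangle},$$
which has the same cohomology with coefficients in $\mu$ as $\Gamma_q$. The restriction of a local point to $\mathcal I$ is its *inertia*.

Up to a universal sign, $\mathrm{inv}_q$ is the edge map $H^2(\Pi_q,\mu)\to H^1(\overline{\langle\sigma_q\rangle},\mathrm{Hom}(\mathcal I,\mu))$ followed by evaluation at $\sigma_q$. For example, if a cocycle $\varphi$ with values in $A$ has inertia $\xi$, and $\beta$ is an unramified cocycle with values in $A^*$, then
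$$\mathrm{inv}_q(\beta\cup\varphi)=[\beta(\sigma_q),\xi].\tag{2.2}$$
Here $[\ ,\ ]$ is, up to sign, the perfect pairing $A^*\times A(-1)\to\mathbb Q/\mathbb Z$.

**Lemma 2.1.** *Let $E$ be an extension of an open subgroup $U\subset\Gamma_S$ by an $\ell$-group $G$. Let $\rho\in Z^2(E,\mu)$, and let $\xi\in G(-1)$ have stabilizer $E_\xi$. There is a homomorphism $\mathrm{res}_{\rho,\xi}:E_\xi\to\mathbb Q/\mathbb Z$, additive in $\rho$ and compatible with conjugation, with the following properties.*

(a) *If $q\notin S$ and $\varphi$ is a local point at $q$ with inertia $\xi$, then $\mathrm{inv}_q\varphi^*\rho=\mathrm{res}_{\rho,\xi}(\varphi(\sigma_q))$.*

(b) *Suppose that $e\in E$ acts trivially on $\mu$ and centralizes $\xi(\mathcal I)$. Then $\mathrm{res}_{\rho,\xi}(e)=0$ if and only if $\rho(e,g)=\rho(g,e)$ for all $g\in\xi(\mathcal I)$.*

(c) *The function on $\Gamma_S$ given by*
$$f_{\rho,\xi}(\gamma)=|G|^{-1}\sum_{e\in E_\xi,\ e\mapsto\gamma}\mathbf e(\mathrm{res}_{\rho,\xi}(e))$$
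*factors through a quotient whose order is bounded in terms of $|G|$ and $[\Gamma_S:U]$. It has mean zero if $\mathrm{res}_{\rho,\xi}\ne0$.*

*Proof.* Pull $\rho$ back along $\mathcal I\rtimes E_\xi\to E$, $(\tau,e)\mapsto\xi(\tau)e$. Since $H^j(\mathcal I,\mu)=0$ for $j\ge2$, we can apply the edge map to $H^1(E_\xi,\mathrm{Hom}(\mathcal I,\mu))$. With the appropriate sign, this defines the residue.

Part (a) is functoriality, and (b) is the formula for the edge map on a direct product. For (c), the class $|G|^2\rho$ is inflated from $U$, so $|G|^2$ kills the residue. Hence its kernel has bounded index in $E$, and $f_{\rho,\xi}$ is invariant under the image of this kernel. The mean is a multiple of the integral of a character of $E_\xi$. ∎

### 2.4. Descent

**Lemma 2.2.** *Let $\mathcal H\to Q\leftarrow\Gamma'$ be surjections of profinite groups with kernels $N$ and $R$, and let $Q$ act on $\mu$. Let $\alpha\in Z^3(\mathcal H,\mu)$, and suppose that $\alpha=d\rho$ on $\mathcal N=\mathcal H\times_Q\Gamma'$. Then*
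$$u_\rho(n,r)=\rho(n,r)-\rho(r,n)$$
*is a $Q$-equivariant bilinear pairing $N^{ab}\times R^{ab}\to\mu$. If $u_\rho=0$, then $\rho=\rho_1+\rho_2$ up to a coboundary, where $\rho_1\in C^2(\mathcal H,\mu)$, $\rho_2\in C^2(\Gamma',\mu)$, and $\alpha-d\rho_1=d\rho_2$ is inflated from $Q$.*

*Proof.* By continuity we may assume that the groups and the coefficient module are finite. Let $Y$ be the homotopy pushout of classifying spaces $B\mathcal H\leftarrow B\mathcal N\to B\Gamma'$. The triple $(\alpha,0,\rho)$ is a 3-cocycle in its Mayer–Vietoris complex.

The homotopy fibre of $Y\to BQ$ is the join $BN*BR$. Its reduced homology vanishes below degree $3$, and its third homology is $N^{ab}\otimes R^{ab}$. The restriction of our class to this fibre is $Q$-invariant, and evaluation on the cycles $[n|r]-[r|n]$ shows that it is $u_\rho$.

If $u_\rho=0$, the Serre spectral sequence shows that the class comes from some $\alpha_0\in Z^3(Q,\mu)$. In the Mayer–Vietoris complex this says that $\alpha=\alpha_0+d\rho_1$, $\alpha_0=d\rho_2$, and $\rho-\rho_1-\rho_2$ is a coboundary. ∎

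## 3. The equidistribution theorem

### 3.1. Weights

Let $E$ be a gerbe over $S$. For $g\in E$ acting trivially on $\mu$, let $c_g$ be conjugation by $g$. The usual prism operator
$$(P_gf)(x_1,\dots,x_{j-1})=\sum_{i=0}^{j-1}(-1)^if(x_1,\dots,x_i,g^{-1},c_gx_{i+1},\dots,c_gx_{j-1})$$
satisfies
$$c_g^*-1=dP_g+P_gd.\tag{3.1}$$
Let $\alpha\in Z^3(E,\mu)$ and put $h_g=P_g\alpha$. Then $c_g^*\alpha-\alpha=dh_g$. Also $h_{gg'}$ and $c_{g'}^*h_g+h_{g'}$ differ by a coboundary; see the appendix of [Ki].

An *$\alpha$-weight* at $v$ is a complex function $w(\varphi,t)$, where $\varphi$ is a local point and $t\in C^2(\Gamma_v,\mu)$ satisfies $dt=\varphi^*\alpha$, with the following properties.

* **(W1)** $w(\varphi,t+c)=\mathbf e_v(c)\,w(\varphi,t)$ for every cocycle $c$.
* **(W2)** $w(c_g\varphi,t+\varphi^*h_g)=w(\varphi,t)$ for every $g\in G$.
* **(W3)** If $v=q\notin S$, then $w(\varphi\theta,\theta^*t)=w(\varphi,t)$ whenever $t$ is defined on $\Pi_q$ and $\theta$ is an automorphism of $\Pi_q$ that is the identity on $\mathcal I$ and on $\Pi_q/\mathcal I$.

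Such a $\theta$ acts trivially on $H^2(\Pi_q,\mu)$. If $\alpha=0$, we identify $w$ with the function $w(\varphi,0)$.

By (3.1) and naturality, the following operations produce weights:

* pulling back along a homomorphism of gerbes;
* multiplying weights, which adds their cocycles, and complex conjugation, which negates the cocycle;
* restricting the inertia to a $G$-stable set;
* summing over the lifts of a local point of a quotient gerbe from which $\alpha$ is inflated;
* *shifting*: if $\alpha=\alpha'+d\rho$, then $w(\varphi,t+\varphi^*\rho)$ is an $\alpha'$-weight.

If $q\notin S$ and $\varphi$ is unramified, there is an unramified choice $t_\varphi$ of $t$, unique up to coboundaries. The *unramified weight* is $\mathbf e_q(t-t_\varphi)$ for such $\varphi$, and $0$ for ramified $\varphi$.

Given weights $w_v$ for $v\in T$ and a $T$-point $\varphi$, choose $t\in C^2(\Gamma_T,\mu)$ with $dt=\varphi^*\alpha$ and put
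$$w(\varphi)=\prod_{v\in T}w_v(\varphi_v,t_v).$$
By reciprocity, this does not depend on $t$. It is unchanged by shifting, or by enlarging $T$ and using unramified weights at the new places.

On a semidirect product $A\rtimes\Gamma_S$ with $A$ abelian, let $x$ denote the tautological 1-cocycle. Points are then identified with 1-cocycles.

**Lemma 3.1.** *Let $E=A\rtimes\Gamma_S$ and $\alpha=x\cup\eta$, where $\eta\in Z^2(\Gamma_S,A^*)$ is not a coboundary. There are $\chi\in Z^1(\Gamma_S,A)$, a cochain $t_\chi$ on $\Gamma_S$ with $dt_\chi=\chi\cup\eta$, and $\zeta\ne1$, such that*
$$\prod_{v\in S}w_v(\varphi_v+\chi,t_v+t_\chi)=\zeta\prod_{v\in S}w_v(\varphi_v,t_v)$$
*for all weights and all $(\varphi_v,t_v)$. Moreover $\alpha$ is not a coboundary.*

*Proof.* For $a\in A$ we have $h_a=-a\cup\eta$, so (W2) reads $w_v(\varphi+da,t+a\cup\eta)=w_v(\varphi,t)$. If $\chi|_{\Gamma_v}=da_v$ for all $v\in S$, the identity therefore holds with $\zeta=\prod_{v\in S}\mathbf e_v(t_\chi-a_v\cup\eta)$.

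If $\eta$ is nontrivial at some $v\in S$, take $\chi=0$ and $t_\chi=0$. Local duality provides invariant elements $a_v$ with $\zeta\ne1$. Otherwise $\zeta^{\pm1}$ is the exponential of the Poitou–Tate pairing of the locally trivial classes $\chi$ and $\eta$, by its description on cochains [Mi, I.4]. That pairing is perfect, so some $\chi$ gives $\zeta\neq1$.

If $\alpha=d\rho$, take $w_v(\varphi,t)=\mathbf e_v(t-\varphi^*\rho)$ and $(\varphi_v,t_v)=(0,0)$. Reciprocity gives $\zeta=1$, a contradiction. ∎

### 3.2. Random primes

Let $\mathbf q=(q_1,\dots,q_n)$ be a tuple of independent, finitely supported random variables. A value of $q_i$ is a prime of $k$ together with a place of $\bar k$ above it and a Frobenius lift $\sigma_{q_i}$. Different indices use disjoint sets of primes.

Let $\delta_D(S)$ be the largest of the numbers
$$\Pr(q_i\text{ lies over }v)\qquad\text{and}\qquad\bigl|\Pr(\pi(\sigma_{q_i})=\phi)-|\Phi|^{-1}\bigr|.$$
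Here $i$ and $v$ are arbitrary, $\pi:\Gamma_S\to\Phi$ runs over the surjections with $|\Phi|\le D$, and $\phi\in\Phi$. With independent copies $\mathbf q^{(j)}$ of $\mathbf q$, put
$$\mathcal E_D(S)=\mathbb E\,\delta_D(S\cup\mathbf q^{(1)}\cup\dots\cup\mathbf q^{(D)}).$$

A quantity is *negligible over $S$* if its absolute value is at most
$$D^{|S|}\,\mathcal E_D(S)^{1/D}.$$
The constant $D$ may depend on $k,K,\ell,n$ and a bound for $|G|$. It must not depend on $S$, the gerbe, the weights, or the law of $\mathbf q$.

We use the following consequences without comment.

* The mean of $f(\sigma_{q_i})$ is negligible if $f$ is a bounded function of mean zero on a quotient of $\Gamma_S$ of bounded order.
* Sums of $C^{|S|}$ negligible terms are negligible, as are square roots of negligible terms.
* Let $S'$ be obtained from $S$ by adding parts of boundedly many independent samples. By Jensen's inequality, the mean of a quantity negligible over $S'$ is negligible over $S$.
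* By the trivial bounds, samples that meet $S$ or one another contribute negligibly.

### 3.3. Statement

Suppose we are given $\alpha$-weights of absolute value at most $1$ at each $v\in S$, and at each value of each $q_i$ outside $S$. Define
$$W(\mathbf q)=\frac1{|G|}\sum_{(S\cup\mathbf q)\text{-points }\varphi}w(\varphi).$$
Let $\mathrm{Triv}(E,\alpha)$ be the set of $\rho\in C^2(E,\mu)$ with $d\rho=\alpha$, modulo coboundaries and $Z^2(\Gamma_S,\mu)$. It is empty or a torsor under $B(E)$. Define
$$\Lambda_v(\rho)=\frac1{|G|}\sum_{\varphi_v}w_v(\varphi_v,\varphi_v^*\rho),\qquad M(\mathbf q)=\frac1{|(G^*)^\Gamma|}\sum_{\rho\in\mathrm{Triv}(E,\alpha)}\ \prod_{v\in S\cup\mathbf q}\Lambda_v(\rho).$$
Set $W=M=0$ when $\mathbf q$ meets $S$.

The weights are *$m$-rich* if there are sets $\Omega_1,\dots,\Omega_n\subset G(-1)$ such that:

* the weight at $q_i$ is always supported on local points with inertia in $\Omega_i$;
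* for every proper subgroup $N\subset G$ that is normal in $E$, at least $m$ of the $\Omega_i$ are disjoint from $N(-1)$.

**Theorem 3.2.** *For every $g_0$ there is an $m$ with the following property. If $E$ is a split gerbe over $S$ with $|G|\le g_0$, $\alpha\in Z^3(E,\mu)$, and the weights are $m$-rich, then $\mathbb E(W-M)$ is negligible over $S$.*

## 4. Proof of Theorem 3.2

### 4.1. The induction

Both $W$ and $M$ are multilinear in the weights. So we may assume that each $\Omega_i$ is a single $E$-orbit. Call a set of indices *generating* if its orbits generate $G$. Every generating set contains one with at most $|G|$ elements.

Say that $\alpha$ has *degree at most $d$* if, as a function on $E^3$, it is killed by the $(d+1)$-st power of the augmentation ideal of $\mathbb Z[G^3]$, acting by left translation.

Every class has a representative whose degree is bounded in terms of $|G|$. Indeed, let $p^s$ be the order of the Sylow $p$-subgroup of $G$. By Hochschild–Serre and $H^3(\Gamma_S,\mu)=0$, the $p$-part of the class is killed by $p^{3s}$. It is inflated from the quotient of $E$ by the prime-to-$p$ part of $G$, and there it has a representative with values in $\mu_{p^{3s}}$. Finally, the augmentation ideal of a $p$-group over $\mathbb Z/p^{3s}$ is nilpotent.

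Shifting changes neither $W$ nor $M$. It therefore suffices to prove the theorem for cocycles of degree at most $d$, with constants allowed to depend on $d$.

Let $G=G_1\supset G_2\supset\dots\supset G_c\ne1$ be the nontrivial terms of the lower central series. We use lexicographic induction on
$$(c,\ |G_c|,\ d),$$
for all $g_0$ at once. Put
$$A=G/G_2,\qquad \mathcal H=E\times_{\Gamma_S}E,\qquad Q=A\rtimes\Gamma_S,\qquad\Delta\alpha=\mathrm{pr}_1^*\alpha-\mathrm{pr}_2^*\alpha.$$
Write $\bar e$ for the image of $e$ in $\Gamma_S$. The map $(e,e')\mapsto(ee'^{-1},\bar e)$ is a surjection $\mathcal H\to Q$ with kernel
$$N=\{(g,g')\in G^2: g\equiv g'\bmod G_2\}.$$

The case where the class of $\Delta\alpha$ is not inflated from $Q$ is treated in §4.2. If it is inflated from $Q$, pull it back along $e\mapsto(e,s(\bar e))$, where $s$ is an $S$-point. This shows that the class of $\alpha$ is inflated from $E/G_2$. That case is treated in §4.3 when $c\ge2$ and in §4.4 when $c=1$.

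### 4.2. Doubling

Suppose that the class of $\Delta\alpha$ is not inflated from $Q$. Then $\alpha$ is not a coboundary, so $M=0$. We must show that $\mathbb EW$ is negligible.

**Step 1: the induction parameters decrease.** The $j$-th term of the lower central series of $N$ consists of pairs in $G_j^2$ that are congruent modulo $G_{j+1}$, and it contains the diagonal of $G_j$. So $N$ has class $c$ and $|N_c|=|G_c|$.

Let $V_j$ be the group of functions on $E^3$ of degree at most $j$, with $V_{-1}=0$. Let $U_j$ be the group of functions on $\mathcal H^3$ of the form
$$\mathrm{pr}_1^*f-\mathrm{pr}_2^*f+\mathrm{pr}_1^*f',\qquad f\in V_{j+1},\ f'\in V_j.$$
The group $N^3$ is generated by the diagonal copy of $G^3$ and by $G_2^3\times1$. For $g\in G_2^3$, the element $g-1$ lies in the square of the augmentation ideal. Hence $N^3$ acts trivially on each $U_j/U_{j-1}$. Also $U_{-1}=0$, because functions of degree $0$ are inflated from $\Gamma_S^3$.

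Since $0\neq\Delta\alpha\in U_{d-1}$, we have $d\geq1$, and $\Delta\alpha$ has degree at most $d-1$ with respect to $N$.

**Step 2: Cauchy–Schwarz.** Choose a generating set $J$ with $|J|\le|G|$, and let $I$ be its complement.

For $i\in I$ and $q=q_i$, consider the functions that satisfy (W1) and are supported on inertia in $\Omega_i$. They form a Hilbert space of bounded dimension, with $\|w\|^2=\sum_\varphi|w(\varphi,t)|^2$. The transformations in (W2) give a unitary action of $G$ on it. The orthogonal projection onto the invariants has kernel
$$K_q(\varphi,t;\varphi',t')=\frac1{|G|}\sum_{g\in G:\ c_g\varphi=\varphi'}\mathbf e_q(t-t'+\varphi^*h_g).$$
As a function of $((\varphi,\varphi'),t-t')$, this is a $\Delta\alpha$-weight for $\mathcal H$. It is supported on inertia in
$$\Omega_i'=\{(\xi,g\xi):\xi\in\Omega_i,\ g\in G\}\subset N(-1).$$

Expand each $w_{q_i}$, $i\in I$, in an orthonormal basis of the invariants. Apply Cauchy–Schwarz in $\mathbf q_I$ and in the basis elements. With two independent copies $\mathbf y,\mathbf y'$ of $\mathbf q_J$, we obtain
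$$|\mathbb EW|^2\ll\mathbb E_{\mathbf y,\mathbf y'}\,\mathbb E_{\mathbf q_I}\sum_{(\varphi,\varphi')}\ \prod_{v\in S}w_v\bar w_v\prod_{q\in\mathbf y}w_q\prod_{q\in\mathbf y'}\bar w_q\prod_{i\in I}K_{q_i}.$$
The factors $w$ are evaluated at $\varphi$, and the factors $\bar w$ at $\varphi'$.

We may assume that $S,\mathbf y,\mathbf y'$ are disjoint. Put $S'=S\cup\mathbf y\cup\mathbf y'$. Insert unramified weights for $\varphi'$ at $\mathbf y$ and for $\varphi$ at $\mathbf y'$. The inner sum then runs over the $(S'\cup\mathbf q_I)$-points of $\mathcal H$.

Let $\chi$ be the image in $Q$ of a contributing point. It is unramified at $\mathbf q_I$, so it is a homomorphism $\Gamma_{S'}\to Q$. It is surjective, because its inertia at $\mathbf y$ generates $A$ as a module. There are at most $C^{|S'|}$ possibilities for $\chi$.

Fix $\chi$. The points above it are the points of the gerbe $\mathcal N=\mathcal H\times_Q\Gamma_{S'}$, whose kernel is $N$. Let $W_{\mathcal N}(\mathbf q_I)$ be the corresponding sum. It suffices to show that $\mathbb EW_{\mathcal N}$ is negligible over $S'$.

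The weights for $\mathcal N$ are $(m-|G|)$-rich. To see this, note that $\mathcal N$ maps onto $\mathcal H$. If a subgroup of $N$ is normal in $\mathcal H$ and has first projection $G$, then taking commutators with $G\times1$ shows that it contains $G_2\times1$. Its second projection maps onto $A$, so it equals $G$ by nilpotence. The subgroup is therefore $N$.

**Step 3: the case where $\mathcal N$ is split.** By Step 1 and induction, it suffices to show that each $\rho\in\mathrm{Triv}(\mathcal N,\Delta\alpha)$ contributes negligibly to the mean of the main term.

Let $R=\ker\chi$. By Lemma 2.2 and our assumption, $u_\rho\ne0$. Its left kernel $N_0$ is thus a proper subgroup of $N$ that is normal in $\mathcal H$. Choose $i\in I$ with $\Omega'_i$ disjoint from $N_0(-1)$.

For $g\in G$, put
$$E^{(g)}=\{(e,\gamma)\in E_{S'}:\ (e,c_ge)\text{ maps to }\chi(\gamma)\in Q\}.$$
This is the preimage of a subgroup of $\Gamma_{S'}$ of index at most $|G|$ that contains $R$. Let $j_g:E^{(g)}\to\mathcal N$ be the map induced by $e\mapsto(e,c_ge)$. Then $\rho_g=j_g^*\rho+h_g$ is a 2-cocycle on $E^{(g)}$. The formula for $K_q$ and Lemma 2.1(a) give
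$$\Lambda_{q_i}(\rho)=\frac1{|N|}\sum_{g\in G}\sum_{\xi\in\Omega_i}f_{\rho_g,\xi}(\sigma_{q_i}).$$

The cochain $h_g$ vanishes when either argument lies in $R$. So for $r\in R$ and $\tau\in\mathcal I$,
$$\rho_g(\xi(\tau),r)-\rho_g(r,\xi(\tau))=u_\rho(j_g\xi(\tau),r).$$
By the choice of $i$, this is not identically zero. By Lemma 2.1(b) and (c), every $f_{\rho_g,\xi}$ has mean zero. Thus $\mathbb E\Lambda_{q_i}(\rho)$ is negligible. The other local factors are bounded and independent of $q_i$, so this case is complete.

**Step 4: the general case.** Let $\mathbf q'$ be an independent copy of $\mathbf q_I$. If $W_{\mathcal N}(\mathbf q')\ne0$, then $\mathcal N$ splits over $S''=S'\cup\mathbf q'$. Put unramified weights at $\mathbf q'$ and apply Step 3 to the surjection $\Gamma_{S''}\to Q$. It shows that $\mathbb EW_{\mathcal N}$ is negligible over $S''$. Hence
$$|\mathbb EW_{\mathcal N}|^2\le\mathbb E_{\mathbf q'}\bigl(|W_{\mathcal N}(\mathbf q')|\cdot|\mathbb EW_{\mathcal N}|\bigr)$$
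is negligible over $S'$.

### 4.3. Removing a central subgroup

Suppose that $c\ge2$ and that $\alpha$ is inflated from $E/G_2$. Let $Z\subset G_c$ be a minimal normal subgroup of $E$. It is central in $G$, it lies in $G_2$, and it is a simple $\Gamma_S$-module. Put $\bar E=E/Z$ and $\bar G=G/Z$.

A normalized continuous set-theoretic section $\bar E\to E$ gives a coordinate $z\in C^1(E,Z)$ and an extension cocycle $\omega\in Z^2(\bar E,Z)$ with $dz=-\omega$. No nonzero character of $Z$ extends to $G$. Therefore
$$a\cup\omega\text{ is not a coboundary on }\bar G\quad\text{for }0\ne a\in Z^*.\tag{4.1}$$

**Step 1: Poisson summation.** Let $E'=Z^*\rtimes\bar E$, with tautological cocycle $x$. This is a split gerbe with kernel $G'=Z^*\times\bar G$. Both $G'$ and $\bar G$ precede $G$ in the order on $(c,|G_c|)$. So the theorem holds for these kernels and all cocycles, say with richness $m'$. We take $m\ge2m'$.

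Put $\alpha'=\alpha-x\cup\omega$. On $E\times_{\bar E}E'$ we have $\alpha=\alpha'+d(x\cup z)$. Hence
$$\hat w_v((\beta,\bar\varphi),t)=\frac1{|Z|}\sum_{\varphi\text{ lifting }\bar\varphi}w_v(\varphi,t+\beta\cup\varphi^*z)$$
is a bounded $\alpha'$-weight. Let $W'$ be the associated sum. We claim that $W'=W$.

Fix a $T$-point $\bar\varphi$ of $\bar E$, where $T=S\cup\mathbf q$. If $\bar\varphi^*\omega$ is not a coboundary on $\Gamma_T$, then $\bar\varphi$ has no lifts. In that case Lemma 3.1, applied over $T$, shows that $\sum_\beta\hat w(\beta,\bar\varphi)=0$.

Otherwise choose a lift $\varphi_0$ and a cochain $t$ with $dt=\bar\varphi^*\alpha$. The lifts are the maps $\chi\varphi_0$ with $\chi\in Z^1(\Gamma_T,Z)$. By (W2), $F_v(\chi)=w_v(\chi\varphi_0,t)$ depends only on the class of $\chi$. Moreover
$$\hat F_v(\beta)=\hat w_v((\beta,\bar\varphi),t-\beta\cup\varphi_0^*z).$$
So (2.1) proves the claim.

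**Step 2: the surviving dual points.** A cocycle $\psi\in Z^1(\bar E,Z^*)$ defines a section $\bar E\to E'$. Pulling back $\hat w$ gives $(\alpha-\psi\cup\omega)$-weights for $\bar E$. Call the resulting sum and main term $W_\psi$ and $M_\psi$. We claim that
$$\mathbb E\Bigl(W'-\frac1{|Z|}\sum_{\psi\in Z^1(\bar E,Z^*)}W_\psi\Bigr)\text{ is negligible.}\tag{4.2}$$
By multilinearity, we may assume that $\hat w_{q_i}$ is supported on a single $E'$-orbit $\Omega_i'$ above the image of $\Omega_i$.

Suppose first that these orbits are $m'$-rich. The graph of each $\psi|_{\bar G}$ is a proper subgroup of $G'$ that is normal in $E'$, so all the $W_\psi$ vanish. For $a\in Z^*$ we have $P_a\alpha'=a\cup\omega$ on $\bar G$. By (3.1) and (4.1), $\alpha'$ is not a coboundary. So $\mathbb EW'$ is negligible by induction.

Otherwise some proper subgroup of $G'$, normal in $E'$, contains all the $\Omega_i'$ except those in an index set $I_0$ with $|I_0|<m'$. This subgroup maps onto $\bar G$. Since $Z^*$ is simple, it is the graph of an equivariant homomorphism $\psi_0:\bar G\to Z^*$. As $\bar E$ is split, $\psi_0$ extends to a cocycle on $\bar E$.

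Fix $\mathbf q_{I_0}$ and put $S'=S\cup\mathbf q_{I_0}$. For a contributing point $(\beta,\bar\varphi)$, the cocycle $\beta-\bar\varphi^*\psi_0$ is ramified at $q_i$ exactly when $i\in I_0$. Thus
$$W'=\frac1{|Z|}\sum_{\chi\in Z^1(\Gamma_{S'},Z^*)}W_{\psi_0+\chi},$$
where the terms on the right are sums for $\bar E_{S'}$. Also $W_\psi=0$ unless $\psi|_{\bar G}=\psi_0$, because the orbits outside $I_0$ generate $\bar G$. If $I_0$ is empty, the difference in (4.2) is therefore zero.

If $I_0$ is not empty, all the $W_\psi$ in (4.2) vanish. Each contributing $\chi$ has $\chi(r)\ne0$ for some $r\in\ker(\Gamma_{S'}\to\Gamma_S)$. As an element of $\bar E_{S'}$, this $r$ centralizes $\bar G$, and on $\bar G$ we have
$$P_r\bigl(\alpha-(\psi_0+\chi)\cup\omega\bigr)=\chi(r)\cup\omega.$$
By (4.1) the main term again vanishes. Induction over $S'$ proves (4.2).

**Step 3: the main terms.** By induction, each $\mathbb E(W_\psi-M_\psi)$ is negligible. It remains to prove that $|Z|^{-1}\sum_\psi M_\psi=M$.

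If $d\bar\rho=\alpha-\psi\cup\omega$, then $\rho=\bar\rho+\psi\cup z$ satisfies $d\rho=\alpha$. By the definition of $\hat w$, the local factors of $\bar\rho$ and $\rho$ agree. Also $\bar G^*=G^*$. So it suffices to show that
$$\coprod_\psi\mathrm{Triv}(\bar E,\alpha-\psi\cup\omega)\longrightarrow\mathrm{Triv}(E,\alpha)$$
is surjective with fibres of size $|Z|$.

Let $d\rho=\alpha$ and $a\in Z$. By (3.1), $P_a\rho$ restricts to a homomorphism on $G$, so it vanishes on $Z\subset G_2$. Thus the cocycle $\rho|_Z$ is symmetric. It is a coboundary, since $\mu$ is divisible. Hochschild–Serre gives the exact sequence
$$0\to H^1(\bar E,Z^*)\xrightarrow{\ \psi\mapsto\psi\cup z\ }H^2\bigl(C^\bullet(E,\mu)/C^\bullet(\bar E,\mu)\bigr)\to H^2(Z,\mu),$$
and surjectivity follows.

Each fibre is a torsor under the kernel of the same map for $\alpha=0$. The kernel of inflation $H^2(\bar E,\mu)\to H^2(E,\mu)$ consists of the classes $a\cup\omega$ with $a$ invariant. Together with the exact sequence, this shows that our kernel consists of the pairs $(da,-a\cup\omega)$ with $a\in Z^*$. These pairs are distinct by (4.1). This completes the case $c\ge2$.

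### 4.4. The abelian case

Now $E=A\rtimes\Gamma_S$. For a cocycle $\varphi$ with values in $A$, write $\alpha(\varphi)$ for the pullback of $\alpha$. After shifting, we may assume that $\alpha(0)=0$.

Let $x,y$ be the tautological cocycles on $E_2=A^2\rtimes\Gamma_S$. For a cochain $f$ on $E$, put $\partial f=f(x+y)-f(x)-f(y)$. Since the class of $\Delta\alpha$ is inflated from $Q$, the cocycle $\partial\alpha$ is a coboundary.

A *splitting* is a cochain $\kappa\in C^2(E_2,\mu)$ with
$$d\kappa=\partial\alpha,\qquad\kappa(x,0)=\kappa(0,y)=0.$$
Splittings exist: given any solution of the first equation, subtract $\kappa(x,0)+\kappa(0,y)-\kappa(0,0)$. We identify splittings that differ by a coboundary. The cochain $\kappa^{\top}(x,y)=\kappa(y,x)$ is another splitting, and we call $\kappa$ *symmetric* if $\kappa^\top=\kappa$ under this identification.

The cochains on $A^j\rtimes\Gamma_S$ that vanish when any one of the $j$ coordinates is zero form a direct summand of the cochain complex. By Künneth and Hochschild–Serre, its cohomology vanishes below degree $j$, and in degree $j$ it consists of the invariant $j$-linear forms. In particular, two splittings differ by $x\cup_Ly$ for a unique invariant bilinear form $L:A\times A\to\mu$.

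**Lemma 4.1.** *Let $\kappa$ be symmetric. After changing $(\alpha,\kappa)$ by some $(d\rho,\partial\rho)$, we have*
$$\alpha=x\cup\eta,\qquad\kappa=x\cup_Ly,\qquad L(a,a')=\epsilon(a)\epsilon(a').$$
*Here $\eta\in Z^2(\Gamma_S,A^*)$, and $\epsilon:A\to\mu[2]=\mathbb F_2$ is an invariant homomorphism.*

*Proof.* Let $\tilde C(E)$ and $\tilde C(E_2)$ be the summands just described. Form the complex $\mathcal C^j=\tilde C^j(E)\oplus\tilde C^{j-1}(E_2)$ with differential $(\alpha,\kappa)\mapsto(d\alpha,\partial\alpha-d\kappa)$. Let $\mathcal C_0$ be the same complex with $\Gamma_S$ replaced by the trivial group.

The map $\partial$ identifies $H^2(A,\mu)$ with the group $\mathrm{Alt}$ of alternating forms inside the group $\mathrm{Bil}$ of bilinear forms. Hence $H^0(\mathcal C_0)=H^2(\mathcal C_0)=0$ and $H^1(\mathcal C_0)=A^*$, and there is an exact sequence
$$0\to\mathrm{Bil}/\mathrm{Alt}\to H^3(\mathcal C_0)\to H^3(A,\mu).$$
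By the spectral sequence $H^i(\Gamma_S,H^j(\mathcal C_0))\Rightarrow H^{i+j}(\mathcal C)$, the kernel of $H^3(\mathcal C)\to H^3(\mathcal C_0)$ consists of the classes $(x\cup\eta,0)$.

We now compute the image of $(\alpha,\kappa)$ in $H^3(\mathcal C_0)$. Using square brackets for evaluation on group elements, put
$$s(a,a')=\kappa[(a,0),(0,a')]-\kappa[(0,a'),(a,0)].$$
Symmetry gives $s(a,a')=-s(a',a)$. Evaluating $d\kappa=\partial\alpha$ on the shuffles of $(a,0)$ with $(0,a'),(0,a'')$ gives
$$s(a,a'+a'')-s(a,a')-s(a,a'')=\alpha[a,a',a'']-\alpha[a',a,a'']+\alpha[a',a'',a].$$
Let $a$ have order $r$. Take $a''=a$ and sum over $a'\in\langle a\rangle$ to get
$$-r\,s(a,a)=\sum_{a'\in\langle a\rangle}\alpha[a,a',a].$$
The right side is the image of $\alpha$ in $H^3(\langle a\rangle,\mu)\cong\mu[r]$. Since $2s(a,a)=0$, it vanishes when $r$ is even. When $r$ is odd it is killed by both $2$ and $r$, so it vanishes again.

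Write $A$ as a direct sum of cyclic groups. Since $\partial\alpha$ is a coboundary, the class of $\alpha|_A$ is the sum of the pullbacks of its restrictions to the summands. It is therefore zero.

So the image of $(\alpha,\kappa)$ is an invariant class $L_0\in\mathrm{Bil}/\mathrm{Alt}$. The function $s(a,a')+s(a',a)$ depends only on this image, and equals $L_0(a,a')+L_0(a',a)$. Thus $L_0$ is skew-symmetric, and $\epsilon(a)=L_0(a,a)$ is an invariant homomorphism to $\mu[2]$. With $L$ as in the statement, $L_0-L$ is alternating. Hence $(\alpha,\kappa-x\cup_Ly)$ lies in the kernel described above. ∎

**Step 1: unramified translations.** Fix a splitting $\kappa$ and a prime $q\notin S$. For an unramified local cocycle $u$, put
$$(T_uw)(\varphi,t)=w\bigl(\varphi+u,\ t+t_u+\kappa(\varphi,u)\bigr).$$
This operator preserves weights. Indeed, it is obtained by pulling back along $x+y$, shifting by $\kappa$, and fixing the second coordinate. That coordinate is unchanged by conjugation by $A\times0$ and by the automorphisms in (W3).

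We have $T_uT_{u'}=T_{u+u'}$. To see this, take $t_{u+u'}=t_u+t_{u'}+\kappa(u,u')$. The discrepancy is then
$$\kappa(\varphi,u)+\kappa(\varphi+u,u')-\kappa(u,u')-\kappa(\varphi,u+u').$$
This is pulled back from a 2-cocycle on $A^3\rtimes\Gamma_S$ that vanishes when any coordinate is zero. So it is a coboundary.

By multilinearity, we may now assume that there are $\xi_i\in\Omega_i$ and homomorphisms $\lambda_i:A\to\mathbb Q/\mathbb Z$ such that $w_{q_i}$ is supported on inertia $\xi_i$ and
$$T_uw_{q_i}=\mathbf e\bigl(\lambda_i(u(\sigma_{q_i}))\bigr)\,w_{q_i}.$$
We may also assume that for each $i$ some $w_{q_i}$ is nonzero.

By (2.2), adding $x\cup_Ly$ to $\kappa$ changes $\lambda_i$ by $\pm L(\xi_i,\cdot)$. Say that a splitting is *adapted* to $i$ if it makes $\lambda_i=0$. At most one splitting is adapted to a given generating set.

**Step 2: cancellation.** *Let $I\sqcup J$ be a partition of the indices into generating sets. Then $\mathbb EW$ is negligible, unless there is a splitting $\kappa$ adapted to $I$ such that $\kappa^\top$ is adapted to $J$.*

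For $i\in I$, the local points with inertia $\xi_i$ form a torsor under the unramified cocycles if $\sigma_{q_i}$ fixes $\xi_i$. Otherwise there are none. So $w_{q_i}$ is a bounded scalar times a $\lambda_i$-eigenfunction that satisfies (W1) and has absolute value $1$ on these points.

Apply Cauchy–Schwarz in $\mathbf q_I$ to remove the scalars. As in §4.2, this doubles $\mathbf q_J$ to $\mathbf y,\mathbf y'$. Put $S'=S\cup\mathbf y\cup\mathbf y'$. Write the two points as $\varphi+\chi$ and $\varphi$, where $\chi\in Z^1(\Gamma_{S'},A)$.

Fix $\chi$, and a cochain $t_\chi$ on $\Gamma_{S'}$ with $dt_\chi=\alpha(\chi)$. The summand is $\prod_vF_v(\varphi)$, where
$$F_v(\varphi)=w_v\bigl(\varphi+\chi,\ t+t_\chi+\kappa(\varphi,\chi)\bigr)\,\overline{w'_v(\varphi,t)}.$$
Here $w,w'$ are the weights of the two copies, including the unramified weights. Each $F_v$ is a function on $H^1(\Gamma_v,A)$. For $v\in S'$ this follows from (W1) and (W2). For $i\in I$, the function $F_{q_i}$ is $\mathbf e(\lambda_i(\chi(\sigma_{q_i})))$ times the indicator function of inertia $\xi_i$.

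Apply (2.1) to the sum over $\varphi$. Only $\beta\in Z^1(\Gamma_{S'},A^*)$ contribute. For $i\in I$ and $\sigma=\sigma_{q_i}$ we have
$$\hat F_{q_i}(\beta)=\mathbf 1_{\sigma\xi_i=\xi_i}\ \mathbf e\bigl(\lambda_i(\chi(\sigma))+[\beta(\sigma),\xi_i]\bigr).$$
Let $R=\ker(\Gamma_{S'}\to\Gamma_S)$. Averaging over cosets of $R$ shows that the term for $\beta$ has negligible mean unless
$$\lambda_i(\chi(r))+[\beta(r),\xi_i]=0\qquad\text{for all }r\in R,\ i\in I.\tag{4.3}$$

Suppose that a nonzero term satisfies (4.3). Since $J$ is generating, $\chi(R)=A$. The submodule $\beta(R\cap\ker\chi)$ annihilates $\xi_i$ for every $i\in I$, so it is zero. Thus $\beta|_R$ is the composite of $\chi|_R$ with an equivariant map $A\to A^*$.

Adding a suitable $x\cup_Ly$ to $\kappa$ translates the dual variable and preserves (4.3). So we may assume that $\beta|_R=0$. Then (4.3) says that $\kappa$ is adapted to $I$.

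Finally let $q\in\mathbf y$ have index $j$. The function $F_q$ is supported on unramified cocycles, and there it is a multiple of the character $\lambda_j$ attached to $\kappa^\top$. Since $\beta$ is unramified at $q$ and $\hat F_q(\beta)\ne0$, this character is trivial. This proves the assertion.

**Step 3: conclusion.** Take $m>2|G|$ and partition the indices into three generating sets $I_1,I_2,I_3$. Apply Step 2 with $J=I_3$, and again with $J=I_1$. If both splittings exist, they coincide, since both are adapted to $I_2$. This splitting is adapted to every index, and it is symmetric because its transpose is adapted to $I_3$. So $\mathbb EW$ is negligible unless there is a symmetric splitting adapted to every index.

Similarly, let $\rho\in\mathrm{Triv}(E,\alpha)$, normalized so that $\rho(0)=0$. Then $\partial\rho$ is a symmetric splitting. Translating by unramified cocycles shows that
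$$\Lambda_{q_i}(\rho)=0\quad\text{unless }\partial\rho\text{ is adapted to }i.\tag{4.4}$$

We may therefore assume that a symmetric splitting adapted to every index exists. Put it in the form given by Lemma 4.1. Then $0$ is also a splitting. We show that $\epsilon=0$.

At $q=q_i$, choose an unramified cochain $\beta_q$ with $d\beta_q=\eta$, and use $t=-\varphi\cup\beta_q$. For $\tau\in\mathcal I$, let $\theta$ be the automorphism in (W3) with $\theta(\sigma_q)=\tau\sigma_q$. Then
$$\varphi\theta=\varphi+u,\qquad\theta^*t=t+t_u,$$
where $u$ is unramified and $u(\sigma_q)=\xi_i(\tau)$. So (W3) says that $T_uw_q=w_q$ for the splitting $0$. Since $x\cup_Ly$ is adapted to $i$, this gives $L(\xi_i,\xi_i(\tau))=0$. Hence $\epsilon$ kills every $\xi_i$, so $\epsilon=0$.

Thus $\alpha=x\cup\eta$, and the splitting $0$ is adapted to every index. Suppose that $\eta$ is not a coboundary. Translation by the cocycle $\chi$ of Lemma 3.1 leaves the factors at $\mathbf q$ unchanged, so $W=\zeta W$ and $W=0$. The same lemma gives $M=0$.

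If $\eta=d\beta_0$, shifting by the additive cochain $-x\cup\beta_0$ reduces us to $\alpha=0$ and $\kappa=0$. The weights at $\mathbf q$ are then invariant under unramified translation, so (2.1) gives
$$W=\frac1{|(A^*)^\Gamma|}\sum_{\beta\in H^1(\Gamma_S,A^*)}\prod_v\Lambda_v(\beta\cup x).$$
The classes $\beta\cup x$ are exactly the elements of $B(E)$ that are trivial on $A$. Every other class $\rho$ has $\partial\rho\ne0$, and so contributes nothing to $M$ by (4.4). Hence $W=M$. This completes the proof of Theorem 3.2. ∎

## 5. Counting

### 5.1. Indicator weights

When the weights at the random primes only record types, the main term does not grow as more places are fixed.

**Proposition 5.1.** *Let $E$ be a gerbe over $S_1\subset S$, and let $\alpha=0$. Let the weights at $S$ take values in $[0,1]$. Let $w_{q_i}$ be the indicator function of inertia in an $E$-orbit $\Omega_i$, and assume that these orbits are $m$-rich, with $m$ as in Theorem 3.2. Put*
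$$M_1(\mathbf q)=\frac1{|(G^*)^\Gamma|}\sum_{\rho\in B(E)}\prod_{v\in S\cup\mathbf q}\Lambda_v(\rho).$$
*Then $M_1\ge0$, and the positive part of $\mathbb E(W-M_1)$ is negligible over $S$. If $E_S$ is split, then $\mathbb E(W-M_1)$ is negligible.*

*Proof.* Orthogonality of the characters of $B(E)$ gives $M_1\ge0$.

Suppose that $E_S$ is split, and apply Theorem 3.2 to it. For $\rho\in B(E_S)$, apply Lemma 2.2 to $E\to\Gamma_{S_1}\leftarrow\Gamma_S$.

If $u_\rho\ne0$, choose an $\Omega_i$ outside its left kernel. By Lemma 2.1, $\Lambda_{q_i}(\rho)=\sum_{\xi\in\Omega_i}f_{\rho,\xi}(\sigma_{q_i})$ has negligible mean. If $u_\rho=0$, then Lemma 2.2 and $H^3(\Gamma_{S_1},\mu)=0$ show that $\rho$ comes from $B(E)$.

The map $B(E)\to B(E_S)$ is injective. Indeed, the classes trivial on $G$ embed in $H^1(\Gamma_{S_1},G^*)$, on which inflation is injective. This proves the split case.

In general, let $\Theta$ be the positive part of $\mathbb E(W-M_1)$, so that $\Theta\le\mathbb EW$. Whenever $W(\mathbf q')\ne0$, the gerbe splits over $S\cup\mathbf q'$, and so $\Theta$ is negligible over that set. Hence $\Theta^2\le\mathbb E_{\mathbf q'}(W(\mathbf q')\Theta)$ is negligible over $S$. ∎

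### 5.2. Analytic input

Return to the setting of Theorem 1.3. Take $\ell=2|G|$, and let $m$ be given by Theorem 3.2 with $g_0=|G|$. Put $\mathcal L=\log X$. For a finite set $\Sigma$ of primes, let $\mathbf N\Sigma$ be the product of their norms.

We use three known results. In the first two, $F/k$ is a nontrivial Galois extension of degree at most $D$ with absolute discriminant $d_F$, and $\psi$ is a faithful irreducible character of $\mathrm{Gal}(F/k)$. The sums are over unramified primes.

**(A)** [LOS, Definition 1.8 and Theorem 1.9]. Fix $0<\eta<1$. There is an exceptional set of fields, with $O(U^{2\eta})$ members satisfying $d_F\le U$, outside which
$$\Bigl|\sum_{\mathbf Nq\le y}\psi(\sigma_q)\Bigr|\le y\exp(-c\sqrt{\log y})\qquad\text{for } y\ge(\log d_F)^{2+D/(2\eta)}.$$
The constant $c>0$ and the implied constant depend only on $k,D,\eta$.

**(B)** Fix $B_1,B_2>0$. If $d_F\le(\log y)^{B_1}$, then $\sum_{\mathbf Nq\le y}\psi(\sigma_q)\ll y(\log y)^{-B_2}$. This is the Chebotarev theorem of Lagarias and Odlyzko [LaO], with the exceptional zero bounded by the theorems of Stark [St] and Siegel.

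**(C)** Let $h$ be a multiplicative function supported on squarefree ideals, with $0\le h(q)\le C$. Then
$$\sum_{\mathbf N\mathfrak a\le y}h(\mathfrak a)\ll_{k,C}\frac y{\log y}\exp\Bigl(\sum_{\mathbf Nq\le y}\frac{h(q)}{\mathbf Nq}\Bigr).$$
This is [HT, Theorem 01], applied after grouping ideals by norm.

**Lemma 5.2.** *Fix $D$, $\varepsilon>0$ and $A_1>0$. For large $X$ there is a family $\mathcal D$ of finite sets of primes outside $S_0$ such that*
$$\sum_{\Sigma\in\mathcal D}(\mathbf N\Sigma)^{-1/2}\ll\mathcal L^{-A_1},$$
*and with the following property. Let $T$ be a set of primes with $\log\mathbf NT\ll\mathcal L$ that contains no member of $\mathcal D$. Then every nontrivial irreducible character $\psi$ of a quotient of $\Gamma_{S_0\cup T}$ of order at most $D$ satisfies*
$$\sum_{\mathbf Nq\le y}\psi(\sigma_q)\ll y\mathcal L^{-A_1}\qquad\text{for }y\ge\exp(\mathcal L^\varepsilon).$$

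*Proof.* Take $\eta=1/(8D)$. For each exceptional field $F$ with $d_F>\mathcal L^{4DA_1}$, put into $\mathcal D$ the set $\Sigma$ of primes outside $S_0$ that ramify in $F$. Since $d_F\ll(\mathbf N\Sigma)^D$, the first bound follows from the count in (A). The second follows from (A) for nonexceptional fields, and from (B) for fields with $d_F\le\mathcal L^{4DA_1}$. ∎

Call a set of primes *clean* if it contains no member of $\mathcal D$.

### 5.3. Boxes

A *profile* $\mathfrak n$ consists of:

* a $G$-conjugacy class of local solutions of finite height at each $v\in S_0$;
* a finite set of primes outside $S_0$, each carrying a type with $f<\infty$.

Let $\omega(\mathfrak n)$ be the number of these primes, and let $P(\mathfrak n)$ be the product of the norms of those of nonminimal type. Every solution of finite height has a profile, which determines its height $H(\mathfrak n)$.

Below, $C$ depends only on the embedding problem and the height. A profile belongs to at most $C^{\omega(\mathfrak n)+1}$ solutions. For any constant $C_1$ and any set of primes $\Sigma$, Rankin's trick gives
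$$\sum_{H(\mathfrak n)\le2X,\ \Sigma\subset\mathfrak n}C_1^{\omega(\mathfrak n)}\ll X^{1/a}\mathcal L^{C_2}\prod_{q\in\Sigma}\frac{C_2}{\mathbf Nq},\tag{5.1}$$
where $C_2$ depends on $C_1$.

Fix a small $\varepsilon>0$ and a large $A_0$. Divide $(\exp(\mathcal L^\varepsilon),\infty)$ into intervals $(y,y(1+\mathcal L^{-A_0})]$. By the prime ideal theorem, each contains the norms of $\asymp y\mathcal L^{-A_0}/\log y$ primes.

A prime of $\mathfrak n$ is *large* if it has minimal type and norm greater than $\exp(\mathcal L^\varepsilon)$. Call $\mathfrak n$ *regular* if $P(\mathfrak n)\le\mathcal L^{A_0}$ and its large primes lie in distinct intervals.

For large $A_0$, the irregular profiles of height at most $2X$ contribute $o(X^{1/a})$, even with weight $C^{\omega(\mathfrak n)}$. For two primes in one interval, this follows by summing (5.1) over such pairs. For large $P(\mathfrak n)$, insert the factor $(P(\mathfrak n)/\mathcal L^{A_0})^{1/(2a)}$ in Rankin's trick. We discard these profiles.

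For regular $\mathfrak n$, let $\mathcal J$ be the set of types carried by at least $m$ large primes. Call the large primes with types in $\mathcal J$ *movable*, and call the rest of the profile its *core*. The *box* of $\mathfrak n$ consists of the profiles obtained by moving each movable prime within its interval, keeping its type.

We consider only boxes all of whose heights are at most $2X$. Within such a box, heights vary by a factor $1+O(\mathcal L^{1-A_0})$. A box is *generic* if $\mathcal J$ contains every minimal type.

Let $\mathcal J\ne\emptyset$, and let $N$ be the normal subgroup generated by $\mathcal J$. Let $\bar\varphi:\Gamma\to\mathcal G/N$ be a proper solution, ramified only at $S_0$ and at primes of the core whose types are not contained in $N(-1)$. Let $S_1$ consist of $S_0$ and the places ramified in $\bar\varphi$. The lifts of $\bar\varphi$ are the points of the gerbe
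$$E_{\bar\varphi}=\mathcal G\times_{\mathcal G/N}\Gamma_{S_1}.$$
It satisfies the condition of §2.2 with the fixed field $K$, because $G$ is nilpotent. It maps onto $\mathcal G$, so its nontrivial orbits on $N(-1)$ are the types contained in $N(-1)$.

Take as weights the indicator functions prescribed by $\mathfrak n$, and put
$$M_{\bar\varphi}(\mathfrak n)=\frac{|N|}{|(N^*)^\Gamma|}\sum_{\rho\in B(E_{\bar\varphi})}\ \prod_{v\in S_0\cup\mathfrak n}\Lambda_v(\rho)\ \ge0.$$
At a prime $q\notin S_1$ of type $\Omega\subset N(-1)$ we have $|\Lambda_q(\rho)|\le\nu_\Omega(\bar\varphi(\sigma_q))$, where
$$\nu_\Omega(\bar e)=|N|^{-1}\,\#\{(\xi,e):\ \xi\in\Omega,\ e\in\mathcal G\text{ lifts }\bar e,\ e\xi=\xi\}.$$
By the orbit–stabilizer formula, $\nu_\Omega$ is a class function on $\mathcal G/N$ with mean $1$. All local factors are bounded, and $|B(E_{\bar\varphi})|\le C^{|S_1|}$.

**Lemma 5.3.** *For a box $\mathcal B$ and $\bar\varphi$ as above, put*
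$$\mathcal R(\mathcal B,\bar\varphi)=\#\{\text{lifts of }\bar\varphi\text{ with profile in }\mathcal B\}-\sum_{\mathfrak n\in\mathcal B}M_{\bar\varphi}(\mathfrak n).$$
*The sum of the positive parts of $\mathcal R$ over all $(\mathcal B,\bar\varphi)$ is $O(X^{1/a}/\mathcal L)$. So is the sum of $|\mathcal R|$ over the pairs for which $E_{\bar\varphi}$ is split.*

*Proof.* In each box select $m$ intervals of each type in $\mathcal J$. Fix all the other primes, and let $S$ consist of these and $S_0$.

Let $q_i$ be uniform among the primes of the $i$-th selected interval. Choose its place of $\bar k$ and its Frobenius lift by conjugating a fixed choice by a uniformly random representative of $\mathrm{Gal}(F_*/k)$. Here $F_*$ is a finite Galois extension containing all the finitely many fields that occur in $\mathcal E_D(S)$. These choices affect neither the count nor the main term. They make the law of $\sigma_{q_i}$ conjugation invariant in each relevant quotient, so that it is determined by characters.

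The weights are $m$-rich. By Proposition 5.1, the sums in question are
$$\ll\sum_{\mathfrak n}(CD)^{\omega(\mathfrak n)}\,\mathcal E_D(S(\mathfrak n))^{1/D},$$
where $D$ is independent of $A_1$.

If $S\cup\mathbf q^{(1)}\cup\dots\cup\mathbf q^{(D)}$ is clean, Lemma 5.2 shows that its $\delta_D$ is $O(\mathcal L^{A_0+1-A_1})$.

Otherwise this set contains some $\Sigma\in\mathcal D$. Write $\Sigma=\Sigma_1\sqcup\Sigma_2$, with $\Sigma_1\subset S$ and with $\Sigma_2$ contained in the samples. The set $\Sigma_2$ has bounded size, and the probability that the samples contain it is $\ll\mathcal L^{O(1)}/\mathbf N\Sigma_2$. Applying (5.1) to $\Sigma_1$ gives
$$\sum_{\mathfrak n}\mathcal E_D(S(\mathfrak n))\ll X^{1/a}\mathcal L^{O(1)}\Bigl(\mathcal L^{-A_1}+\sum_{\Sigma\in\mathcal D}(\mathbf N\Sigma)^{-1/2}\Bigr)\ll X^{1/a}\mathcal L^{O(1)-A_1}.$$
The exponent $O(1)$ is independent of $A_1$. Hölder's inequality and (5.1) finish the proof once $A_1$ is large enough. ∎

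When $N=G$, the map $\bar\varphi$ is the given one to $\mathrm{Gal}(K/k)$. We then write $E$ for $E_{\bar\varphi}$ and $M(\mathfrak n)$ for $M_{\bar\varphi}(\mathfrak n)$. The same formula defines $M(\mathfrak n)\geq0$ for every profile.

**Lemma 5.4.** *The nongeneric boxes contribute $O(X^{1/a}\mathcal L^{b-3/2})$, both to the number of proper solutions and to $\sum_{\mathfrak n}M(\mathfrak n)$.*

*Proof.* By (5.1) and Lemma 5.2, we may discard the boxes whose core $\mathfrak n_0$ is not clean.

For any other box there are at most $C^{\omega(\mathfrak n_0)+1}$ choices of $\bar\varphi$. Each $\nu_\Omega(\bar\varphi(\sigma_q))$ has mean $1+O(\mathcal L^{-2})$ on each interval, and there are $O(\mathcal L)$ movable primes. So, apart from the errors in Lemma 5.3, a box $\mathcal B$ contributes $\ll C^{\omega(\mathfrak n_0)}|\mathcal B|$ to either quantity. When $\mathcal J=\emptyset$, this is the trivial bound.

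Fix $\mathcal J$ with $|\mathcal J|\le b-1$. Fix also the data at $S_0$ and the nonminimal primes, with product of norms $P\le\mathcal L^{A_0}$. The product of the remaining primes has norm $\ll X^{1/a}P^{-1-1/a}$.

There are fewer than $bm$ large primes with types outside $\mathcal J$. At the cost of a constant factor, we may give each of them weight $1/(4b)$. Summing over types, we can then apply (C) with $h(q)=|\mathcal J|+\tfrac14$ for $\mathbf Nq>\exp(\mathcal L^\varepsilon)$ and $h(q)=bC$ otherwise. The result is
$$\ll X^{1/a}P^{-1-1/a}\,\mathcal L^{|\mathcal J|-3/4+bC\varepsilon}.$$
Take $\varepsilon=1/(4bC)$. The sum over the nonminimal primes, each with weight $C$, converges. ∎

### 5.4. Proof of Theorem 1.3(ii)

Here $E$ is split by $\varphi_0$, and $N=G$ for generic boxes.

Every solution in a generic box is proper. Indeed, the intersection of its image with $G$ maps onto a submodule of $G^{ab}$ containing all the minimal types. This submodule is $G^{ab}$, so the intersection is $G$ by nilpotence.

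We now evaluate $\sum_{H(\mathfrak n)\le X}M(\mathfrak n)$. Its Dirichlet series is
$$\mathcal Z(s)=\frac{|G|}{|(G^*)^\Gamma|}\sum_{\rho\in B}\prod_v\mathcal Z_v(\rho,s),\qquad \mathcal Z_v(\rho,s)=\frac1{|G|}\sum_{\varphi_v}\frac{\mathbf e_v(\varphi_v^*\rho)}{H_v(\varphi_v)^s}.$$
For a type $\Omega$, choose $\xi\in\Omega$ and define the Artin representation
$$V_{\rho,\Omega}=\bigl(\mathrm{Ind}_{E_\xi}^E\,\mathbf e(\mathrm{res}_{\rho,\xi})\bigr)^G.$$
By Lemma 2.1(a), for $q\notin S_0$ we have
$$\mathcal Z_q(\rho,s)=1+\sum_\Omega\mathrm{tr}(\sigma_q\mid V_{\rho,\Omega})\,\mathbf Nq^{-f(\Omega)s}.$$
So $\prod_v\mathcal Z_v(\rho,s)$ equals $\prod_{\Omega\text{ minimal}}L(as,V_{\rho,\Omega})$ times a function holomorphic on a neighbourhood of $\mathrm{Re}\,s\ge1/a$.

The invariants of $V_{\rho,\Omega}$ have dimension $1$ if $\mathrm{res}_{\rho,\xi}=0$, and dimension $0$ otherwise. Hence $\mathcal Z$ is holomorphic on $\mathrm{Re}\,s\ge1/a$, apart from a pole of order at most $b$ at $s=1/a$. Only the subgroup $B_0\subset B$ of classes with zero residue at every minimal type contributes to the term of order $b$.

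That term is nonzero. By orthogonality, $\sum_{\rho\in B_0}\prod_v\mathcal Z_v(\rho,s)$ is a sum of nonnegative terms, indexed by the families of local solutions orthogonal to $B_0$. Consider the families that agree with $\varphi_0$ at $S_0$ and are unramified or of minimal type elsewhere. They are orthogonal to $B_0$, by reciprocity and Lemma 2.1(a). As $s\to1/a^+$, they contribute
$$\gg\prod_{q\notin S_0}\Bigl(1+\sum_{\Omega\text{ minimal}}\nu_\Omega(\sigma_q)\,\mathbf Nq^{-as}\Bigr)\gg(as-1)^{-b}.$$

Since $M(\mathfrak n)\ge0$, Delange's Tauberian theorem [Dl] gives
$$\sum_{H(\mathfrak n)\le X}M(\mathfrak n)\sim cX^{1/a}\mathcal L^{b-1},$$
with the constant $c>0$ stated in the theorem.

Finally, bound the number of proper solutions from below using the boxes all of whose heights are at most $X$. Bound it from above using the boxes that contain a profile of height at most $X$. By Lemmas 5.3 and 5.4, we may replace the count by $\sum M(\mathfrak n)$ in both bounds, with error $o(X^{1/a}\mathcal L^{b-1})$. Heights vary by a factor $1+o(1)$ within a box, so both bounds are asymptotic to $cX^{1/a}\mathcal L^{b-1}$. ∎

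### 5.5. Proof of Theorem 1.3(i)

Let $N$ be generated by all the minimal types. For each proper solution $\bar\varphi:\Gamma\to\mathcal G/N$, lifting $\bar\varphi$ is an embedding problem of the kind treated in (ii), with the same $a$ and $b$. So its proper lifts of height at most $X$ number
$$(c(\bar\varphi)+o(1))X^{1/a}\mathcal L^{b-1}.$$
Here $c(\bar\varphi)>0$ if $\bar\varphi$ has a lift of finite height, and $c(\bar\varphi)=0$ otherwise. By hypothesis, some $c(\bar\varphi)$ is positive.

Outside $S_0$, the map $\bar\varphi$ can ramify only at primes of nonminimal type. So for each $U$, only finitely many $\bar\varphi$ arise from profiles with $P(\mathfrak n)\le U$. It remains to bound the number of proper solutions with $P(\mathfrak n)>U$. By Lemmas 5.3 and 5.4, it suffices to bound the sum of $M_{\bar\varphi}(\mathfrak n)$ over generic boxes.

Fix the data at $S_0$ and the nonminimal primes. Suppose that there are $r$ of them, with product of norms $P\in(U,\mathcal L^{A_0}]$. There are at most $C^{r+1}$ choices of $\bar\varphi$, and the field of each has discriminant $\ll P^{O(1)}$.

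Let $\delta>0$. Use the bound $\nu_\Omega\le|G|$ for $\mathbf Nq\le\exp(P^{\delta/|G|})$, and use (B) for larger primes. This gives
$$\sum_{\mathbf Nq\le X^2}\frac{\nu_\Omega(\bar\varphi(\sigma_q))}{\mathbf Nq}\le\log\mathcal L+\delta\log P+O_\delta(1).$$
By (C), the sum over $\bar\varphi$ and over the primes of minimal type is
$$\ll_\delta C^rP^{-1-1/a+b\delta}X^{1/a}\mathcal L^{b-1}.$$
Take $\delta=1/(4ab)$ and sum over the nonminimal primes. The number of proper solutions of height at most $X$ with $P(\mathfrak n)>U$ is
$$\ll\bigl(U^{-1/(2a)}+o(1)\bigr)X^{1/a}\mathcal L^{b-1}.$$
Let $X\to\infty$ and then $U\to\infty$. The series $c=\sum_{\bar\varphi}c(\bar\varphi)$ converges, and the asymptotic formula holds with this constant. ∎
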